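\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem*{Corollary}{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{Remark}{Remark}

\def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}} \def\fp{{\mathbb F}_p}
\def\O{{\mathcal O}} \def\E{{\mathcal E}} \def\R{{\mathcal R}} \def\GG{{\mathcal G}}
\def\q{{\mathfrak q}} \def\QQ{{\mathfrak Q}}
\def\Gal{{\rm Gal}} \def\Cl{{\rm Cl}} \def\df{{\rm Def}} \def\cor{{\rm cor}}

\begin{document}

\title{Ozaki's theorem for infinite $p$-class field towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime. Ozaki proved that every finite $p$-group is the $p$-class tower group of a number field. We prove a version of this theorem for infinite towers. Let $p$ be $2$ or $3$, and let $G$ be the Galois group of the maximal pro-$p$ extension of an arbitrary number field with prescribed finite bounds on its ramification. We show that every extension of $G$ by a finite $p$-group is a $p$-class tower group. In suitable degrees it occurs for $\gg X$ fields of discriminant at most $X$. For every $p$, we realize the same groups when the degree of the base field is large enough. As a consequence we answer in the negative, for every $p$, two questions of Hajir, Maire and Ramakrishna on the deficiency of infinite $p$-class tower groups. We also find one infinite group of deficiency zero that is the $3$-class tower group of a positive proportion of all quartic fields.
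\end{abstract}

\maketitle

Let $p$ be a prime number. For a number field $K$, write $K_\emptyset$ for the largest pro-$p$ extension of $K$ in which no place, finite or infinite, ramifies. Put $G_K=\Gal(K_\emptyset/K)$. The groups of the form $G_K$ are the \emph{$p$-class tower groups}, and it is a basic problem to decide which pro-$p$ groups they are. Shafarevich \cite{Sh} and Koch \cite{Koch} showed that the deficiency $\df(G_K)=r(G_K)-d(G_K)$, the relation rank minus the generator rank, satisfies
\begin{equation}\label{SK}
0\leq \df(G_K)\leq d(\O_K^\times).
\end{equation}
For finite groups the problem was solved by Ozaki \cite{Oz}: all finite $p$-groups occur. His theorem has been refined in \cite{HMR2}, \cite{MS} and \cite{Kim}, always for finite towers. Infinite towers exist by Golod and Shafarevich \cite{GS}. In that case one usually controls only a finite quotient of $G_K$, or the leading terms of its relations, as in \cite{Vo}.

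\medskip

Ozaki's method needs many \emph{Minkowski units}. These are units of a layer $F$ of the tower that generate, modulo $p$th powers, a free $\fp[\Gal(F/K)]$-module. Let $\lambda_K$ be the number of independent Minkowski units that persist in all layers. Hajir, Maire and Ramakrishna \cite[Theorem A]{HMR} proved
\begin{equation}\label{HMR}
d(\O_K^\times)-\lambda_K-\beta_K\leq \df(G_K)\leq d(\O_K^\times)-\lambda_K ,
\end{equation}
where $\beta_K\leq d(G_K)$ is a correction term recalled in the Notations. They expected the upper bound in (\ref{SK}) to be attained very often by infinite towers, and they asked \cite[\S 3.5]{HMR}:
\begin{itemize}
\item[(Q1)] If $G_K$ is infinite, is $\df(G_K)\geq d(\O_K^\times)-\beta_K$?
\item[(Q2)] If $\mu_p\subset K$ and $d(G_K)\geq 3+2\sqrt{r_1+r_2+2}$, is $\df(G_K)=d(\O_K^\times)$?
\end{itemize}

In this work we show that infinite towers can have almost as many Minkowski units as Dirichlet's theorem allows. We then use these units to realize infinite groups exactly.

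\medskip

A \emph{bound} on $K$ is a family $\R=(R_v)$ of finite Galois $p$-extensions $R_v/K_v$, one for each place $v$, almost all of them trivial. Put $|\R|=\prod_v[R_v:K_v]$. Let $K_\R$ be the largest pro-$p$ extension of $K$ which, at each $v$, becomes unramified over $R_v$. Put $G_{K,\R}=\Gal(K_\R/K)$. The bound may be tame, wild or archimedean, and the trivial bound gives $G_K$.

We say that a surjection $\pi:\Gamma\to G_{K,\R}$ of pro-$p$ groups is \emph{realized} by a finite extension $L/K$ if $K_\R\subset L_\emptyset$ and some isomorphism $G_L\simeq\Gamma$ turns the restriction map $G_L\to G_{K,\R}$ into $\pi$.

\begin{Theorem}\label{A}
Let $p\in\{2,3\}$. Let $K$ be any number field, $\R$ any bound on $K$, and $\pi:\Gamma\to G_{K,\R}$ any surjection of pro-$p$ groups with finite kernel. Then $\Gamma$ is a $p$-class tower group. More precisely, for infinitely many $n$, the map $\pi$ is realized by $\gg X$ fields $L$ of degree $n$ with $|{\rm disc}(L)|\leq X$, as $X\to\infty$.
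\end{Theorem}

Ozaki's theorem is the case $K=\Q$ with the trivial bound. For $p\leq 3$, Theorem \ref{A} shows that the class of $p$-class tower groups is closed under extensions with finite $p$-group kernel, and that each of its members occurs in arbitrarily large degree. The class also contains $\Gal(K_\emptyset/k)$ for every finite Galois $p$-extension $K/k$. By (\ref{HMR}), the fields $L$ in the theorem satisfy $\lambda_L\geq d(\O_L^\times)-r(\Gamma)$.

\medskip

The main step of the proof works for every prime.

\begin{Theorem}\label{B}
Let $p$ be any prime. Let $\pi:\Gamma\to G$ be a surjection of pro-$p$ groups with finite kernel, and let $m\geq1$. There is a constant $c(\pi,m)$ with the following property. If $G=G_{K,\R}$ with $|\R|\leq m$ and $[K:\Q]\geq c(\pi,m)$, then $\pi$ is realized by a finite extension of $K$.
\end{Theorem}

We deduce, for every $p$, that all extensions of $G_K$ by finite $p$-groups are $p$-class tower groups as soon as $\lambda_K>d(G_K)$ (Corollary \ref{threshold}). The same holds for $G_{K,\R}$ when $K$ is a high enough layer of a cyclotomic $\Z_\ell$-extension of an abelian field (Corollary \ref{layers}). These layers also show that (Q1) and (Q2) have negative answers for every $p$, even in fixed degree.

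\begin{Theorem}\label{C}
Let $p$ be any prime. There are a constant $c_p$ and infinitely many integers $n$ such that, for every $t$, some abelian field $K\supset\mu_p$ of degree $n$ has an infinite $p$-class field tower with
$$d(G_K)\geq t,\qquad \df(G_K)+\beta_K\leq c_p,\qquad \lambda_K\geq d(\O_K^\times)-c_p .$$
The same statement holds with ``$K$ totally real'' in place of ``$K\supset\mu_p$''.
\end{Theorem}

Such towers are not rare (see Corollary \ref{quartic}):

\begin{Corollary}
The $3$-class tower group of $\Q(\sqrt{-3321607})$, which is infinite, is also the $3$-class tower group of a positive proportion of all quartic fields $L$, ordered by discriminant. All but at most one of the fields we obtain satisfy $\df(G_L)=0$ and $\lambda_L=d(\O_L^\times)=1$.
\end{Corollary}

\begin{Remark}
There are two ingredients. In \S\ref{coprime} we raise the degree of $K$ without changing $G_{K,\R}$, using extensions of degree prime to $p$. This produces the first Minkowski units. In \S\ref{central} we use them to solve a central embedding problem with two auxiliary primes, in such a way that nothing else is added to the tower. Although the tower is infinite, this can be tested in a single finite layer, chosen before the primes.

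Choosing Frobenius elements by means of Minkowski units is Ozaki's idea \cite{Oz}, and making them generate an augmentation ideal comes from \cite{HMR2}. For a cyclic extension and the trivial bound, Proposition \ref{stable} is a well-known consequence of Burnside's theorem on automorphisms of order prime to $p$.

We do not prove Theorem \ref{A} for $p\geq5$. The only missing input is an analogue of Theorem~\ref{BSW}, that is, a supply of extensions of an arbitrary number field with relative class number prime to~$p$.
\end{Remark}

\medskip

{\bf Notations.}

$\bullet$ For a number field $K$ we denote by
\begin{itemize}
\item[$-$] $\GG_K$ its absolute Galois group, and $(r_1,r_2)$ its signature;
\item[$-$] $\Cl_K$ the $p$-Sylow subgroup of its class group;
\item[$-$] $\E_K=\O_K^\times/(\O_K^\times)^p$. Its dimension is $d(\O_K^\times)=r_1+r_2-1+\delta_K$, where $\delta_K=1$ if $\mu_p\subset K$ and $\delta_K=0$ otherwise;
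\item[$-$] $\beta_K$ the dimension of the space of classes in $\E_K$ that become $p$th powers in $K_\emptyset$. It vanishes if $\delta_K=0$.
\end{itemize}

$\bullet$ For a finite $p$-group $\Delta$ and a finite $\fp[\Delta]$-module $M$, let $t_\Delta(M)$ be the largest rank of a free submodule. One has $t_\Delta(M)=\dim N_\Delta M$, where $N_\Delta=\sum_{g\in\Delta}g$; see \cite[\S2.1]{HMR}. The number $\lambda_K$ is the minimum of $t_{\Gal(F/K)}(\E_F)$ over the finite Galois extensions $F/K$ in $K_\emptyset$.

$\bullet$ A \emph{character} is a continuous homomorphism to $\Z/p$. Local characters are also viewed as characters of $K_v^\times$. Restriction to an extension then corresponds to composition with the norm.

\section{Preliminaries}

This section collects the formal properties of bounds and two facts from class field theory. It ends with a lower bound for the number of Minkowski units in a finite layer of $K_\R/K$.

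\subsection{Bounded ramification}\label{bounds}

Let $\R$ be a bound on $K$. Its \emph{support} is the finite set $S=\{v: R_v\neq K_v\}$. For finite $v$, let $\tilde R_v$ be the compositum of $R_v$ with the unramified $\Z_p$-extension of $K_v$. For infinite $v$, let $\tilde R_v=R_v$. Put $N_v=\Gal(\bar K_v/\tilde R_v)$, a subgroup of $\GG_K$ defined up to conjugacy. A homomorphism from $\GG_K$ to a pro-$p$ group factors through $G_{K,\R}$ if and only if it kills every $N_v$.

The group $G_{K,\R}$ is finitely presented. To see this, let $S'$ be a finite set containing $S$ and the places above $p\infty$. The maximal pro-$p$ extension unramified outside $S'$ has a finitely presented Galois group \cite[Chapter 11]{Koch}, and $G_{K,\R}$ is obtained from it by killing $N_v$ for $v\in S'$. Each such $v$ imposes finitely many relations, because the local pro-$p$ Galois group is finitely generated and $\Gal(\tilde R_v/K_v)$ is finitely presented.

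On a finite extension $L/K$, the bound $\R$ induces the bound $(R_vL_w)_w$, still denoted by $\R$. One has $\tilde R_w=\tilde R_vL_w$ and $K_\R\subset L_\R$. If $L/K$ is Galois and contained in $K_\R$, then $L_\R$ is Galois over $K$ by maximality, and therefore
\begin{equation}\label{open}
L_\R=K_\R .
\end{equation}

Let $T$ be a finite set of primes outside $S$, of norm congruent to $1$ modulo $p$. We denote by $\R+T$ the bound obtained from $\R$ by putting $R_\q=K_\q(\sqrt[p]{\varpi_\q})$ for $\q\in T$, where $\varpi_\q$ is a uniformizer. At $\q$ this allows exactly the ramification indices $1$ and $p$. We will use two facts about it.
\begin{itemize}
\item[$-$] The kernel of $G_{K,\R+T}\to G_{K,\R}$ is generated by the inertia groups above $T$.
\item[$-$] If $L/K$ is cyclic of degree $p$ and ramified at every prime of $T$, then $L_{\R+T}=L_\R$, by Abhyankar's lemma.
\end{itemize}
When $\R$ is trivial we simply write $T$ for $\R+T$.

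\subsection{Characters with prescribed local behavior}

Fix a finite set $S$ of places of $K$. For a finite extension $F/K$, let $W_F\subset F^\times/(F^\times)^p$ be the finite group of classes whose valuation is divisible by $p$ at every prime not above $S$. It contains $\E_F$.

\begin{lemm}\label{exist}
Let $\eta_v$ be a character of $K_v^\times$ for each place $v$, almost all of them unramified. Suppose that $\sum_v\eta_v(x)=0$ for all $x\in W_K$. Then there is a character $\chi$ of $\GG_K$ such that $\chi_v=\eta_v$ if $v\in S$ or $v\mid\infty$, and $\chi_v-\eta_v$ is unramified for every other $v$.
\end{lemm}

\begin{proof}
Let $J$ be the id\`ele group and $J'$ the subgroup of id\`eles that are units at the primes outside $S$. The sum $\eta=\sum\eta_v$ is a character of $J$. If $a=xb^p\in J'$ with $x\in K^\times$ and $b\in J$, then $x\in W_K$, so $\eta(a)=0$. Hence $\eta|_{J'}$ factors through the image of $J'$ in $J/K^\times J^p$. This image is open of finite index in a group of exponent $p$, so the character extends to $J/K^\times J^p$. Class field theory gives $\chi$.
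\end{proof}

\begin{lemm}\label{cheb}
Let $f$ be a linear form on $W_F$. There are infinitely many primes $\QQ$ of $F$, of absolute degree one and of norm $\equiv1\pmod p$, such that some ramified character of $F_\QQ^\times$ induces $f$ on $W_F$.
\end{lemm}

\begin{proof}
Since $[F(\mu_p):F]$ is prime to $p$, Kummer theory identifies ${\rm Hom}(W_F,\mu_p)$ with $\Gal(F(\mu_p,\sqrt[p]{W_F})/F(\mu_p))$. Fix an isomorphism $\mu_p\simeq\Z/p$. By Chebotarev's theorem, infinitely many primes of $F(\mu_p)$ of absolute degree one have Frobenius $f$. Let $\QQ$ lie below one of them, and not above $p$ or $S$. Take the $p$th power residue character on the units of $F_\QQ$, extended by zero on a uniformizer.
\end{proof}

\subsection{Minkowski units in a finite layer}

Let $F/K$ be a finite Galois extension in $K_\R$, with group $\Delta$. Let $\E_{F,\R}$ be the set of $y\in\E_F$ such that $\theta(y)=0$ for every place $w$ of $F$ and every character $\theta$ of $\Gal(\tilde R_w/F_w)$. It is a $\Delta$-submodule of $\E_F$, equal to $\E_F$ when $\R$ is trivial. The following is a variant of \cite[Lemma 2]{Oz}.

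\begin{prop}\label{many}
One has $t_\Delta(\E_{F,\R})\geq d(\O_K^\times)-C$, where $C$ is bounded in terms of $|\Delta|$, $|\R|$ and $d(G_{K,\R})$.
\end{prop}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of these three numbers.

The conditions defining $\E_{F,\R}$ are empty outside the support $S$. There are at most $|\Delta|\log_p|\R|$ places above $S$, and each group $\Gal(\tilde R_w/F_w)$ needs at most $1+\log_p|\R|$ generators. So $\E_{F,\R}$ has bounded codimension in $\E_F$, and it suffices to bound $\dim N_\Delta\E_F$ from below.

The space $N_\Delta\E_F$ is the image of $N_{F/K}\O_F^\times$ in $\E_F$. The kernel of $\E_K\to\E_F$ embeds in $H^1(\Delta,\mu_p(F))$. Hence
$$\dim N_\Delta\E_F\geq d(\O_K^\times)-d\big(\hat H^0(\Delta,\O_F^\times)\big)-d(\Delta).$$
Let $\mathcal U$ be the group of unit id\`eles of $F$, and $C_F$ the id\`ele class group. Consider the exact sequences
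$$1\to\O_F^\times\to\mathcal U\to\mathcal U/\O_F^\times\to1,\qquad 1\to\mathcal U/\O_F^\times\to C_F\to{\rm Pic}(\O_F)\to1 .$$
Together with Tate's isomorphism $\hat H^{-1}(\Delta,C_F)\simeq H_2(\Delta,\Z)$, they give
$$|\hat H^0(\Delta,\O_F^\times)|\leq|\hat H^0(\Delta,\mathcal U)|\cdot|H_1(\Delta,\Cl_F)|\cdot|H_2(\Delta,\Z)| .$$
The first factor is the product of the ramification indices of $F/K$, so it is at most $|\R|$. The third is bounded. Finally, $\Cl_F$ is a quotient of $\Gal(K_\R/F)$ by (\ref{open}), so its rank is at most $|\Delta|\,d(G_{K,\R})$. Thus $H_1(\Delta,\Cl_F)$ has bounded rank. It is killed by $|\Delta|$, so its order is bounded too.
\end{proof}

\section{Raising the degree without changing the tower}\label{coprime}

We show that for an extension of degree prime to $p$, the stability of the whole tower follows from that of the class group. We then recall two sources of such extensions.

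\subsection{A criterion}

\begin{prop}\label{stable}
Let $\R$ be a bound on $K$ with support $S$. Let $L/K$ be an extension of degree $n$ prime to $p$, not necessarily Galois. Suppose that
\begin{itemize}
\item[(i)] $|\Cl_L|=|\Cl_K|$;
\item[(ii)] each finite $v\in S$ has exactly one place above it in $L$, and each real $v\in S$ has exactly one real place above it.
\end{itemize}
Then restriction $G_{L,\R}\to G_{K,\R}$ is an isomorphism, and $|\R|$ is the same over $L$ as over $K$.
\end{prop}

\begin{proof}
The last claim follows from (ii). Put $G=G_{K,\R}$. The restriction map is onto because $p\nmid n$. Suppose that it is not injective. Then $G_{L,\R}$ has a quotient $G'$ that is a central extension of $G$ by $\Z/p$. Let $t:\GG_L\to G'$ be the resulting surjection.

The class of $G'$ in $H^2(\GG_K,\Z/p)$ vanishes on $\GG_L$, so it is zero. Hence $\GG_K\to G$ lifts to a homomorphism $s:\GG_K\to G'$, and $t=s|_{\GG_L}\cdot\chi$ for a character $\chi$ of $\GG_L$. After twisting $s$ by $n^{-1}\cor(\chi)$, we may assume that $\cor(\chi)=0$.

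We first show that $s$ factors through $G$. Let $v$ be a place and put $N=N_v$. Since $N$ dies in $G$, the map $\sigma=s|_N$ is a character. For $g\in\GG_K$ put $N^g=N\cap g\GG_Lg^{-1}$. The map $t$ kills $g^{-1}N^gg$, which is a subgroup $N_w$ of $\GG_L$. As $\Z/p$ is central in $G'$, we get $\chi(g^{-1}xg)=-\sigma(x)$ for $x\in N^g$. The double coset formula now gives
$$0=\cor(\chi)|_N=-\sum_{g\in N\backslash\GG_K/\GG_L}[N:N^g]\,\sigma=-n\sigma .$$
So $\sigma=0$, and $s$ factors through $G$. It follows that $\chi$ factors through $G_{L,\R}$. In particular $\chi$ is unramified outside $S$.

Let $v\in S$ be finite, and let $w$ be the place above it. Since $[L_w:K_v]=n$ is prime to $p$, we have $\Gal(\tilde R_vL_w/L_w)=\Gal(\tilde R_v/K_v)$. So $\chi_w$ is the restriction of a character $\theta$ over $K_v$. Then $n\theta=\cor(\chi)_v=0$, and $\chi_w=0$. If $v\in S$ is real and $w$ is the real place above it, then $\chi_w=\cor(\chi)_v=0$.

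Thus $\chi$ is unramified everywhere. Restriction is injective on the unramified characters of $K$, so by (i) it is onto those of $L$. Since $\cor\circ{\rm res}=n$, we get $\chi=0$. Hence $t=s|_{\GG_L}$ takes its values in the image of a section $G\to G'$. This contradicts the surjectivity of $t$.
\end{proof}

\subsection{Two sources of extensions}

\begin{theo}[Datskovsky--Wright \cite{DW} for $p=3$; Bhargava--Shankar--Wang \cite{BSW} for $p=2,3$]\label{BSW}
Let $(p,n)$ be $(3,2)$ or $(2,3)$, and let $K$ be a number field. Consider the extensions $L/K$ of degree $n$ with $L\otimes K_v$ prescribed at finitely many places, including all infinite ones. Those with $|{\rm disc}(L)|\leq X$ number $\sim cX$ for some $c>0$. Over them, the $p$-torsion of the relative class group has average order $1+p^{-u}$, where $u={\rm rank}\,\O_L^\times-{\rm rank}\,\O_K^\times$.
\end{theo}

The average is at most $2$ when $p=3$. It is at most $3/2$ when $p=2$, since then $u\geq1$. So in both cases $|\Cl_L|=|\Cl_K|$ holds on a set of lower density at least $1/2$.

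\begin{coro}\label{small}
Let $p\in\{2,3\}$, let $n=5-p$, and let $\R$ be a bound on $K$. For every $a\geq1$ there are $\gg X$ extensions $L/K$ of degree $n^a$, with $|{\rm disc}(L)|\leq X$, such that $G_{L,\R}\to G_{K,\R}$ is an isomorphism and $|\R|$ is unchanged.
\end{coro}

\begin{proof}
For $a=1$, require the finite places of the support to be inert. If $p=2$, also require $L\otimes K_v=\mathbb R\times\mathbb C$ at its real places. If $p=3$, the support has no real place. Now apply Theorem \ref{BSW} and Proposition \ref{stable}. For general $a$, fix $a-1$ successive steps and let the last one vary.
\end{proof}

\begin{theo}[Washington \cite{Wa}]\label{Wash}
Let $k$ be an abelian number field, let $\ell\neq p$ be a prime, and let $k_\infty=\bigcup k_i$ be the cyclotomic $\Z_\ell$-extension of $k$. Then $|\Cl_{k_i}|$ is constant for large $i$.
\end{theo}

\section{Central extensions of an infinite tower}\label{central}

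In this section $p$ is any prime. We realize a central extension of $G_{K,\R}$ by $\Z/p$ as a group $G_{K,\R+T}$ with $|T|=2$. Theorems \ref{B} and \ref{A} follow by induction.

\subsection{Choice of a finite layer}

Let $G$ be a finitely presented pro-$p$ group, and let $\tilde G$ be a central extension of $G$ by $\Z/p$.

\begin{defi}
An open normal subgroup $U$ of $G$ is \emph{adapted to $\tilde G$} if every central extension $G'$ of $\tilde G$ by $\Z/p$ has a normal subgroup that maps isomorphically onto $U$.
\end{defi}

Adapted subgroups exist. Indeed, $\tilde G$ is finitely presented, so $H^2(\tilde G,\Z/p)$ is finite and there are finitely many $G'$. In each of them, choose an open normal subgroup that meets the finite group $\ker(G'\to G)$ trivially. Then take for $U$ the intersection of the images of these subgroups in $G$.

If $U$ is adapted, its preimage in any $G'$ is a direct product $U'\times\ker(G'\to G)$ of normal subgroups. Taking images in $\tilde G$, we see that its preimage there is a direct product $\tilde U\times\Z/p$ of normal subgroups.

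\subsection{Two auxiliary primes}

\begin{theo}\label{step}
Let $\R$ be a bound on $K$ with support $S$. Put $G=G_{K,\R}$ and $d=d(G)$. Let $\tilde G$ be a central extension of $G$ by $\Z/p$, and let $U$ be adapted to $\tilde G$. Let $F$ be the fixed field of $U$ and put $\Delta=G/U$. Suppose that
$$t_\Delta(\E_{F,\R})\geq d+1 .$$
For each $v\in S$, let $s_v:\Gal(\tilde R_v/K_v)\to\tilde G$ be a lift of the natural map to $G$.

Then there are a set $T=\{\q_0,\q_1\}$ and an isomorphism $s:G_{K,\R+T}\to\tilde G$ over $G$, such that $s$ is ramified at $\q_0$ and $\q_1$ and restricts to $s_v$ at each $v\in S$.
\end{theo}

\begin{proof}
\emph{Step 1. The obstruction.} For $v\notin S$ the group $\Gal(\tilde R_v/K_v)$ is $\Z_p$ or trivial, so we can choose a lift $s_v$ there too. The class of $\tilde G$ in $H^2(\GG_K,\Z/p)$ is therefore locally trivial. It is zero by the Hasse principle for the Brauer group of $K(\mu_p)$. So $\GG_K\to G$ lifts to some $s':\GG_K\to\tilde G$.

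The map $s'$ is unramified almost everywhere. Indeed, outside $S$ it sends inertia into $\Z/p$, which injects into the finite group $\tilde G/\tilde U$. On the decomposition group at $v$, write $s_v=s'\cdot\theta_v$. The $\theta_v$ are characters, almost all unramified. Define a linear form on $W_K$ by
$$\omega(x)=\sum_v\theta_v(x).$$
We claim that
\begin{equation}\label{norms}
\omega(N_{F/K}\,y)=0\qquad\text{for all } y\in\E_{F,\R}.
\end{equation}
Let $\psi$ be the character of $\GG_F$ obtained by composing $s'$ with the projection $\tilde U\times\Z/p\to\Z/p$. It is $\Delta$-invariant, because $\tilde U$ is normal and $\Z/p$ is central. For $w\mid v$ put $\sigma_w=\psi_w+\theta_v\circ N_{F_w/K_v}$. At the place $w$ given by the chosen decomposition group, $\sigma_w$ is the projection of $s_v$, so it factors through $\Gal(\tilde R_w/F_w)$. By invariance of $\psi$, the same holds at every $w\mid v$. Hence
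$$\omega(N_{F/K}\,y)=\sum_w\sigma_w(y)-\sum_w\psi_w(y).$$
The first sum vanishes by the definition of $\E_{F,\R}$, and the second by reciprocity. This proves~(\ref{norms}).

\smallskip

\emph{Step 2. The first prime.} Fix a free submodule $P\subset\E_{F,\R}$ of rank $d+1$. Let $j:W_K\to W_F$ be the natural map and $N:P\to W_K$ the norm, so that $j\circ N=N_\Delta$. The map $N$ factors through the coinvariants $P_\Delta$, and $N_\Delta:P_\Delta\to P^\Delta$ is an isomorphism. Therefore $N(P)\neq0$ and $N(P)\cap\ker j=0$.

Choose a linear form $f_0$ on $W_K$ that agrees with $\omega$ on $\ker j$ and is nonzero on $N(P)$. By Lemma \ref{cheb}, there are a prime $\q_0\notin S$ of $K$ and a ramified character $\iota_0$ of $K_{\q_0}^\times$ inducing $f_0$.

For a prime $\q\notin S$ of norm $\equiv1\pmod p$, put
$$B_\q=(\O_F/\q\O_F)^\times\otimes\fp .$$
This module is induced from a one-dimensional, hence trivial, module of a decomposition group. So it has a unique maximal submodule. As $\q$ is unramified in $F$, the norm $B_\q\to(\O_K/\q)^\times\otimes\fp$ is onto, and its kernel is that maximal submodule. Thus an element $y\in P$ generates $B_{\q_0}$ if and only if $f_0(Ny)\neq0$.

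Take a basis $e_0,\dots,e_d$ of $P$ with $f_0(Ne_0)\neq0$. After subtracting $\fp[\Delta]$-multiples of $e_0$ from the other basis vectors, we may assume that
\begin{equation}\label{basis}
e_0\text{ generates }B_{\q_0},\qquad e_1,\dots,e_d\text{ vanish in }B_{\q_0}.
\end{equation}
In particular $f_0(Ne_i)=0$ for $i\geq1$.

\smallskip

\emph{Step 3. The second prime.} Let $g_1,\dots,g_d$ generate $\Delta$. Let $\epsilon$ be the augmentation of $\fp[\Delta]$ and $I$ its kernel. Define a $\Delta$-linear map $\phi:P\to\fp[\Delta]$ by
$$\phi(e_0)=-f_0(Ne_0),\qquad \phi(e_i)=g_i-1\quad(1\leq i\leq d).$$
Then $\epsilon\circ\phi=-f_0\circ N$, as both sides are $\Delta$-invariant and agree on the basis. Let $f(y)$ be the coefficient of $1$ in $\phi(y)$, so that $\phi(y)=\sum_gf(g^{-1}y)\,g$.

Since $\omega-f_0$ vanishes on $\ker j$, we can write $\omega-f_0=h\circ j$ for a linear form $h$ on $j(W_K)$. We have $P\cap j(W_K)\subset P^\Delta=N_\Delta P$. By (\ref{norms}), for $y\in P$,
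$$h(N_\Delta y)=(\omega-f_0)(Ny)=-f_0(Ny)=\epsilon\phi(y)=f(N_\Delta y).$$
So $f$ and $h$ agree on $P\cap j(W_K)$, and they have a common extension $f_1$ to $W_F$.

By Lemma \ref{cheb}, $f_1$ is induced by a ramified character $\iota_1$ of $F_{\QQ_1}^\times$, where $\QQ_1$ has degree one and lies above a prime $\q_1\notin S\cup\{\q_0\}$. This prime splits completely in $F$, so $F_{\QQ_1}=K_{\q_1}$. The map $y\mapsto\sum_g\iota_1(g^{-1}y)\,g$ identifies $B_{\q_1}$ with $\fp[\Delta]$, and it identifies the reduction map $P\to B_{\q_1}$ with $\phi$.

By (\ref{basis}), the image of $P$ in $B_{\q_0}\oplus B_{\q_1}$ contains $0\oplus I$ and projects onto $B_{\q_0}$. We have therefore obtained
\begin{equation}\label{coker}
\iota_0+\iota_1=\omega\ \text{ on }W_K,\qquad\big|{\rm coker}(P\to B_{\q_0}\oplus B_{\q_1})\big|\leq p .
\end{equation}

\smallskip

\emph{Step 4. The surjection.} Put $T=\{\q_0,\q_1\}$. Let $\eta_v=\theta_v$ for $v\notin T$, and $\eta_{\q_i}=\theta_{\q_i}-\iota_i$. By (\ref{coker}), Lemma \ref{exist} applies and gives a character $\chi$. Put $s=s'\cdot\chi$.

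At the places of $S$ and at the infinite places, $s$ equals $s_v$. At every other place outside $T$, it agrees with $s_v$ on inertia, so it is unramified. At $\q_0$ and $\q_1$ it maps inertia onto $\Z/p$. Hence $s$ induces a surjection $G_{K,\R+T}\to\tilde G$ over $G$ with the required local behavior.

\smallskip

\emph{Step 5. Injectivity.} Suppose that this surjection has a nontrivial kernel. Then it factors through a quotient $G'$ of $G_{K,\R+T}$ that is a central extension of $\tilde G$ by $\Z/p$. The group $A=\ker(G'\to G)$ has order $p^2$. It is generated by the inertia groups above $T$, which have order $p$. So $A\simeq(\Z/p)^2$.

As $U$ is adapted, its preimage in $G'$ is $U'\times A$. Projecting to $A$ gives a homomorphism $\Psi:\GG_F\to A$. Since $F/K$ is unramified at $T$, the inertia groups above $T$ lie in $\GG_F$, and their images under $\Psi$ generate $A$. Local class field theory therefore gives a surjection
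$$\sum_{w\mid T}\Psi_w:\ B_{\q_0}\oplus B_{\q_1}\longrightarrow A .$$
Let $y\in P$. If $w$ is not above $T$, then $\Psi_w$ factors through $\Gal(\tilde R_w/F_w)$, so $\Psi_w(y)=0$ because $y\in\E_{F,\R}$. By reciprocity, the displayed surjection kills $y$. Now (\ref{coker}) gives $|A|\leq p$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

The split extension allows us to remove ramification.

\begin{lemm}\label{split}
Suppose that the hypothesis on $t_\Delta(\E_{F,\R})$ in Theorem \ref{step} holds for $\tilde G=G\times\Z/p$. Then there is a cyclic extension $L/K$ of degree $p$ such that $G_{L,\R}\to G_{K,\R}$ is an isomorphism. Each $v\in S$ has exactly one place $w$ above it, and $L_w\subset R_v$. The infinite places outside $S$ split in $L$.
\end{lemm}

\begin{proof}
For $v\in S$, let $s_v$ have the natural map as its first component and a nonzero character of $\Gal(R_v/K_v)$ as its second. Theorem \ref{step} gives $G_{K,\R+T}\simeq G\times\Z/p$. Let $L$ be the fixed field of $G\times0$. It has the stated local behavior, and it is ramified at both primes of $T$. By \S\ref{bounds}, $L_\R=L_{\R+T}=K_{\R+T}$. Hence $G_{L,\R}=G\times 0$.
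\end{proof}

\begin{lemm}\label{absorb}
For every finitely presented pro-$p$ group $G$ and every $m\geq 1$, there is a constant $c_1(G,m)$ with the following property. If $G_{K,\R}\simeq G$, $|\R|\leq m$ and $[K:\Q]\geq c_1(G,m)$, then the identity of $G_{K,\R}$ is realized by a finite extension of $K$.
\end{lemm}

\begin{proof}
Fix a subgroup $U$ of $G$ adapted to $G\times\Z/p$. We have $d(\O_K^\times)\geq[K:\Q]/2-1$. So by Proposition \ref{many}, Lemma \ref{split} applies as soon as $[K:\Q]$ exceeds a constant depending only on $G$ and $m$.

That lemma preserves the group, increases the degree, and lowers $|\R|$ unless $|\R|=1$. We can therefore repeat it until the bound becomes trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By \S\ref{bounds}, we may assume that $G$ is finitely presented. Since $\Gamma$ is pro-$p$, we can factor $\pi$ as
$$\Gamma=\Gamma_b\to\Gamma_{b-1}\to\cdots\to\Gamma_0=G,$$
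where each map has a central kernel of order $p$. All the $\Gamma_i$ are finitely presented. For $i<b$, fix a subgroup $U_i\subset\Gamma_i$ adapted to $\Gamma_{i+1}$. Choose $c=c(\pi,m)$ so large that
\begin{itemize}
\item[$-$] $c\geq c_1(G,m)$, and $c\geq c_1(\Gamma_i,p^2)$ for all $i$;
\item[$-$] for each $i<b$ and each field of degree at least $c$ with $p$-class tower group $\Gamma_i$, the hypothesis of Theorem \ref{step} holds for $U_i$ and the trivial bound.
\end{itemize}
The second condition can be met by Proposition \ref{many}.

We show by induction that $\Gamma_i\to G$ is realized by some extension $L_i/K$. For $i=0$ this is Lemma \ref{absorb}. Given $L_i$, apply Theorem \ref{step} over $L_i$ with the trivial bound, so that no lifts $s_v$ have to be supplied. It gives an isomorphism $G_{L_i,T}\simeq\Gamma_{i+1}$ over $\Gamma_i$. The bound $T$ has size $p^2$, so Lemma \ref{absorb} gives an extension $L_{i+1}/L_i$ that realizes the identity of $G_{L_i,T}$. This field realizes $\Gamma_{i+1}\to G$.
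\end{proof}

\subsection{Proof of Theorem \ref{A}}

By Corollary \ref{small}, there is an extension $K'/K$ with $[K':\Q]\geq c(\pi,|\R|)$ over which $G_{K,\R}$ and $|\R|$ are unchanged. By Theorem \ref{B}, some extension $L'/K'$ realizes $\pi$.

Now apply Corollary \ref{small} to $L'$ and the trivial bound. For every $a\geq1$ it gives $\gg X$ extensions $L/L'$ of degree $(5-p)^a$, with $|{\rm disc}(L)|\leq X$, that realize $\pi$. A given field is an extension of $L'$ in at most $[L':\Q]$ ways, so these include $\gg X$ non-isomorphic fields. \qed

\section{Consequences}

We give two cases in which the degree hypothesis of Theorem \ref{B} can be met for every prime $p$. We then turn to (Q1) and (Q2), and to quartic fields.

\subsection{Towers with enough Minkowski units}

\begin{coro}\label{threshold}
Suppose that $\lambda_K>d(G_K)$. Then every surjection of pro-$p$ groups $\Gamma\to G_K$ with finite kernel is realized by extensions of $K$ of arbitrarily large degree.
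\end{coro}

\begin{proof}
Put $G=G_K$. Lemma \ref{split} applies to the trivial bound. It gives an extension $L/K$ of degree $p$, split at infinity, with $G_L\simeq G$. Then $d(\O_L^\times)\geq2d(\O_K^\times)$. Using (\ref{HMR}) for $L$ and then for $K$, we get
$$\lambda_L\geq2d(\O_K^\times)-\df(G)-d(G)\geq\df(G)+2\lambda_K-d(G)>\lambda_K .$$
So the construction can be repeated, and it gives extensions of arbitrarily large degree with group $G$. Apply Theorem \ref{B} to them.
\end{proof}

\begin{coro}\label{layers}
Let $k_\infty=\bigcup k_i$ be as in Theorem \ref{Wash}, and let $\R$ be a bound on $k$ supported at finite places. For all large $i$, the group $G_{k_i,\R}$ is independent of $i$, and each of its extensions by a finite $p$-group is a $p$-class tower group.
\end{coro}

\begin{proof}
Finite places are finitely decomposed in $k_\infty$. So by Theorem \ref{Wash}, Proposition \ref{stable} applies to $k_{i+1}/k_i$ for all large $i$. Thus $G_{k_i,\R}$ and $|\R|$ become constant while the degree tends to infinity. Apply Theorem \ref{B}.
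\end{proof}

\subsection{Proof of Theorem \ref{C}}

Let $k$ be $\Q(\mu_p)$ for the first statement and $\Q$ for the second. Fix an odd prime $\ell\neq p$. By Theorem \ref{Wash}, there is an $i_0$ such that $|\Cl_{k_i}|$ is constant for $i\geq i_0$.

Take distinct primes $q_0,\dots,q_t$ that are congruent to $1$ modulo $2p$ and are primitive roots modulo $\ell^2$. They split completely in $k$, and the set $T$ of primes of $k$ above them is inert in $k_\infty/k$. By Proposition \ref{stable}, the map
\begin{equation}\label{same}
G_{k_i,T}\longrightarrow G_{k_{i_0},T}
\end{equation}
is an isomorphism for all $i\geq i_0$. Note that $i_0$ does not depend on $t$ or on the $q_a$.

Let $M$ be the compositum of the cyclic fields of degree $p$ and conductors $q_0,\dots,q_t$. It is totally real and linearly disjoint from $k_\infty$. Choose a subfield $E\subset M$ of degree $p$ that is ramified at every $q_a$. Then $M/E$ is unramified.

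Put $K_i=k_iE$. This is an abelian field, and its degree $p[k_i:\Q]$ does not depend on $t$. The unramified extension $k_iM/K_i$ shows that $d(G_{K_i})\geq t$. By \S\ref{bounds}, $G_{K_i}$ is the subgroup of $G_{k_i,T}$ fixing $E$. So by (\ref{same}), restriction $G_{K_i}\to G_{K_{i_0}}$ is an isomorphism for $i\geq i_0$. Applying (\ref{SK}) to $K_{i_0}$ gives
$$\df(G_{K_i})\leq n_0:=p[k_{i_0}:\Q].$$
A nontrivial finite $p$-group satisfies $r>d^2/4$, by the Golod--Shafarevich inequality \cite[Chapter 7]{Koch}. Hence $G_{K_i}$ is infinite once $t$ is large in terms of $n_0$, which we may assume.

It remains to bound $\beta_{K_i}$. We may suppose that $\mu_p\subset k$, since otherwise $\beta_{K_i}=0$. Let $u$ be a unit of $K_i$ whose $p$th root generates an unramified extension. That extension comes from $K_{i_0}$, so modulo $p$th powers $u$ is an element of $K_{i_0}^\times$. It follows that
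$$u^{\ell^{\,i-i_0}}\equiv N_{K_i/K_{i_0}}(u)\pmod{(K_i^\times)^p}.$$
Thus the class of $u$ lies in the image of $\E_{K_{i_0}}$, and $\beta_{K_i}\leq n_0$.

The fields $K_i$ with $i\geq i_0$ therefore satisfy $\df(G_{K_i})+\beta_{K_i}\leq2n_0$. The bound on $\lambda_{K_i}$ follows from (\ref{HMR}). \qed

\medskip

To answer (Q1) and (Q2), take $K\supset\mu_p$ in Theorem \ref{C}, with $n>2c_p$ and $t\geq3+2\sqrt{n+2}$. The hypotheses of both questions hold, but $\df(G_K)+\beta_K<n/2\leq d(\O_K^\times)$.

\subsection{Quartic fields}

\begin{coro}\label{quartic}
Let $p=3$ and let $k$ be a quadratic field. The quartic fields $L\supset k$ with $G_L\simeq G_k$ have positive lower density among all quartic fields, ordered by absolute discriminant.

If $k=\Q(\sqrt{-3321607})$, then $G_k$ is infinite. In that case all such $L$, except possibly $k(\mu_3)$, satisfy $\df(G_L)=0$ and $\lambda_L=d(\O_L^\times)=1$.
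\end{coro}

\begin{proof}
There are $O(X)$ quartic fields of absolute discriminant at most $X$ (see \cite{Bh} and \cite{CDO}). So the first claim follows from Corollary \ref{small} with $a=1$.

The class group of $\Q(\sqrt{-3321607})$ has $3$-rank $3$ \cite{Di}. By Koch and Venkov \cite{KV}, an imaginary quadratic field of $3$-class rank at least $3$ has an infinite $3$-class field tower. By (\ref{SK}), $\df(G_k)=0$. If $L\neq k(\mu_3)$, then $d(\O_L^\times)=1$ and $\beta_L=0$, so (\ref{HMR}) gives $\lambda_L=1$.
\end{proof}

\end{document}
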